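\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Torsion on Jacobians of small genus]{Rational torsion points of given order on Jacobians of small genus}
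\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N\geq 2$ be an integer. We construct a curve over $\Q$ of genus at most $(\log N)^{3+o(1)}$ and gonality at most $(\log N)^{1+o(1)}$ whose Jacobian has a rational point of order $N$. Thus a uniform bound for the torsion primes of $g$-dimensional abelian varieties over $\Q$, if there is one, is at least $\exp(g^{1/3-o(1)})$. The curves are level sets of products of binomials, and the torsion comes from the numerator of the area of the polar of the Newton polygon.

As an application, we find for each prime $p$ an abelian variety over $\Q$ of dimension at most $(\log p)^{3+o(1)}$ whose Tate--Shafarevich group has an element of order $p$.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an abelian variety of dimension $g$ over $\Q$. The torsion conjecture predicts that the order of $A(\Q)_{\mathrm{tors}}$ is bounded in terms of $g$ alone. For $g=1$ this is a theorem of Mazur \cite{Mazur}. The conjecture does not say how the bound should depend on $g$. Products of elliptic curves have exponentially many torsion points, but they do not produce large primes. This suggests the following inverse problem.

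\begin{question}\label{q:main}
Given an integer $N$, how small can the dimension of an abelian variety, or of a Jacobian, over $\Q$ with a rational point of order $N$ be?
\end{question}

Flynn \cite{Flynn} constructed hyperelliptic Jacobians realizing long ranges of orders that are linear in the genus, and Lepr\'evost \cite{Lep96} realized every $N\leq 3g$ in genus $g$. Certain orders that are quadratic in $g$, such as $2g^2+2g+1$, also occur \cite{Lep92,KS}. The cuspidal subgroups of the modular Jacobians $J_1(M)$ are far larger \cite{KL}, but their orders are products of generalized Bernoulli numbers, and there is little control over the prime factors. For a prescribed large prime $N$, the explicit families above need a dimension that is a power of $N$. Our main theorem gets by with a small power of $\log N$.

\begin{theorem}\label{thm:main}
Let $\epsilon>0$. For every integer $N\geq 2$, there is a smooth, projective, geometrically irreducible curve over $\Q$ of genus $O_\epsilon((\log N)^{3+\epsilon})$ and gonality $O_\epsilon((\log N)^{1+\epsilon})$ whose Jacobian has a rational point of order $N$.
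\end{theorem}

Multiplying by a power of an elliptic curve gives a statement in each large dimension.

\begin{corollary}
Let $\epsilon>0$, and let $g$ be sufficiently large in terms of $\epsilon$. Then every positive integer $N\leq\exp(g^{1/3-\epsilon})$ is the order of a rational point on a $g$-dimensional abelian variety over $\Q$.
\end{corollary}

One can ask Question \ref{q:main} with the Tate--Shafarevich group in place of the torsion subgroup. Kloosterman \cite{Kloosterman} obtained elements of prime order $p$ in a dimension polynomial in $p$. Shnidman and Weiss \cite{SW} and Flynn and Shnidman \cite{FS} obtained them on geometrically simple abelian varieties of dimension linear in $p$. Our curves give the following.

\begin{theorem}\label{thm:sha}
Let $\epsilon>0$. For every prime $p$, there is an abelian variety $A/\Q$ of dimension $O_\epsilon((\log p)^{3+\epsilon})$ such that $\Sha(A)$ has an element of order $p$.
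\end{theorem}

These results do not determine the exact order of growth in Question \ref{q:main}. If $N$ is odd and $A$ has good reduction at $2$, then $N\leq(1+\sqrt2)^{2g}$, and we do not know whether dimension $O(\log N)$ is attainable. The exponent $3$ is the limit of our construction; see Remark \ref{rem:limit}. We also make no claim that our Jacobians are simple, and the abelian varieties that we build for Theorem \ref{thm:sha} are not geometrically simple.

Both theorems rest on an explicit family of curves. Let $k\geq1$, and let $e_1<\dots<e_k$, $c_1,\dots,c_k$ and $\gamma$ be positive integers such that
\[
\alpha=\frac12\Big(\gamma+\sum_{i=1}^k c_ie_i\Big)\qquad\text{and}\qquad\beta=\frac12\sum_{i=1}^k c_i
\]
are integers. We then call the convex function
\begin{equation}\label{eq:H}
H(s)=\frac12\Big(\gamma+\sum_{i=1}^k c_i|s-e_i|\Big)
\end{equation}
\emph{admissible}, and we call it \emph{primitive} if $\gcd(\alpha,\beta,\gamma,c_1,\dots,c_k)=1$. Set
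\[
S(H)=\int_{-\infty}^{\infty}\frac{ds}{H(s)^2}\in\Q,\qquad V(H)=2\beta\gamma+\sum_{i<j}c_ic_j(e_j-e_i).
\]

\begin{theorem}\label{thm:curve}
Let $H$ be admissible and primitive, and let $N$ be the numerator of $S(H)$. For all but finitely many $t\in\Q$, the equation
\begin{equation}\label{eq:curve}
(x-1)^{\gamma}\prod_{i=1}^k(y-x^{e_i})^{c_i}=t\,x^\alpha y^\beta
\end{equation}
defines a geometrically irreducible curve in $\mathbb{G}_m^2$. Its smooth projective model $C_t$ has genus at most $V(H)$ and gonality at most $2\beta$, and the Jacobian of $C_t$ has a rational point of order $N$.
\end{theorem}

The number $V(H)$ is the area of the Newton polygon of \eqref{eq:curve}. That polygon is centrally symmetric, and $S(H)$ is the area of its polar with respect to the center.

Here is the plan of the proofs. The binomials in \eqref{eq:curve} are units on the affine curve. A suitably normalized product $U$ of their powers corresponds to a piecewise linear function $u$, and the orders of $U$ at the points at infinity are governed by the jumps of the Wronskian $u'H-uH'$. The number $S(H)$ is the only obstruction to making this Wronskian a nonzero constant. So when $N$ divides the numerator of $S(H)$, we obtain a unit whose divisor is divisible by $N$. This is done in Section \ref{sec:curves}. The linear algebra resembles the computation of component groups from dual graphs, as in \cite{Lorenzini}.

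We must then make the numerator of $S(H)$ divisible by a given $N$ while keeping $V(H)$ small. In Section \ref{sec:parabola} we inscribe the graph of $H$ in a parabola. Adding one vertex changes $S(H)$ by a unit fraction, and rescaling three consecutive vertices by $d$ divides this change by $d^3$. In Section \ref{sec:cubes} we show that sums of distinct reciprocal cubes of small integers contain very long arithmetic progressions. Together these facts let us use each unit fraction, in effect, with a large multiplicity at little cost. We clear denominators one at a time, as Martin \cite{Martin} and Croot \cite{Croot} do for Egyptian fractions. Section \ref{sec:sha} proves Theorem \ref{thm:sha} by gluing two isogenies along a common kernel $\mu_p$, a device familiar from the theory of visibility \cite{CM}. No bound on Mordell--Weil ranks is needed. Section \ref{sec:example} contains examples.

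\section{Curves attached to convex functions}\label{sec:curves}

Let $H$ be admissible. It is linear on each of the intervals
\[
I_0=(-\infty,e_1],\qquad I_j=[e_j,e_{j+1}]\quad(0<j<k),\qquad I_k=[e_k,\infty).
\]
It equals $\alpha-\beta s$ on $I_0$ and $\beta s-\alpha+\gamma$ on $I_k$, and its slope increases by $c_i$ at $e_i$. Conversely, consider a non-linear, convex, piecewise linear function whose finitely many breakpoints are positive integers and whose linear pieces have integer coefficients. It is admissible provided that the sum of its two extreme pieces is a positive constant $\gamma$. Direct computation gives
\begin{align}
S(H)&=\frac1{\beta H(e_1)}+\sum_{i=1}^{k-1}\frac{e_{i+1}-e_i}{H(e_i)H(e_{i+1})}+\frac1{\beta H(e_k)},\label{eq:S}\\
V(H)&=\beta\gamma+\sum_{i=1}^kc_iH(e_i).\label{eq:V}
\end{align}

For the rest of this section, $H$ is primitive and $S=S(H)$. Put $f_0=x-1$ and $f_i=y-x^{e_i}$ for $1\leq i\leq k$. Let $\cU\subset\Q(x,y)^*$ be the free abelian group generated by the irreducible polynomials $x,y,f_0,\dots,f_k$, and let
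\[
F=x^{-\alpha}y^{-\beta}f_0^{\gamma}f_1^{c_1}\cdots f_k^{c_k}\in\cU.
\]
Since $H$ is primitive, $F$ is not a proper power in $\cU$. The Newton polygon $\Delta$ of $F$ is a Minkowski sum of segments in the primitive directions $(1,0)$ and $(-e_i,1)$. It is two-dimensional, it is centered at the origin, its edges have lattice lengths $\gamma,c_1,\dots,c_k$, and its area is $V(H)$.

\begin{lemma}\label{lem:saturated}
Let $\ell$ be a prime.
\begin{enumerate}[$(i)$]
\item The field $\Qb(F)$ is algebraically closed in $\Qb(x,y)$.
\item If $U\in\cU$ lies in $\Q(F)^*\cdot\Q(x,y)^{*\ell}$, then $U\in F^{\Z}\cdot\cU^\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in the factorial ring $\mathcal{R}=\Qb[x^{\pm1},y^{\pm1}]$, whose units are the nonzero scalar multiples of monomials.

(i) By Gordan's extension of L\"uroth's theorem \cite[\S1.2]{Schinzel}, the algebraic closure of $\Qb(F)$ in $\Qb(x,y)$ is $\Qb(A/B)$ for some coprime $A,B\in\mathcal{R}$. Write $F=R_1(A,B)/R_2(A,B)$, where $R_1$ and $R_2$ are coprime binary forms of degree $n\geq1$. Independent linear forms in $A$ and $B$ are coprime in $\mathcal{R}$, so each linear factor of $R_2(A,B)$ is a unit. Two independent linear forms cannot both be units, for then $F$ would be a function of a single monomial and $\Delta$ would be a segment. After a linear change of $A,B$ and a rescaling, we may therefore assume that $B=1$, that $F$ is a polynomial of degree $n$ in $A$, and that $A-r$ is a non-unit for every $r\in\Qb$.

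If $r$ is a root of this polynomial, then $A-r$ is a non-unit dividing $F$, so it is divisible by some $f_i$. Every $f_i$ vanishes at $(1,1)$, and hence $r=A(1,1)$. Thus there is only one root, and $F$ is an $n$th power in $\mathcal{R}$. It follows that $n=1$.

(ii) We first claim that, for $\tau\in\Qb^*$, the element $F-\tau$ is not a unit times an $\ell$th power in $\mathcal{R}$. Suppose that $F-\tau=\chi G^\ell$ with $\chi$ a unit. The Newton polygon of $F-\tau$ is $\Delta$, so every edge of $\Delta$ has lattice length divisible by $\ell$. Hence $F=\chi_1G_1^\ell$ with $\chi_1$ a unit. The Newton polygons of $G$ and $G_1$ are translates of each other, so after multiplying $G$ by a unit we may assume that $\chi=\chi_1$. Then
\[
\prod_{\zeta^\ell=1}(G_1-\zeta G)=\tau\chi^{-1}
\]
is a unit, and so is each factor. Consequently $G_1$ has at most two terms. This is impossible because $\Delta$ is two-dimensional, and the claim follows.

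Now suppose that $U=F^j\prod_{\tau\neq0}(F-\tau)^{n_\tau}\cdot G^\ell$ with $G\in\Qb(x,y)^*$. The elements $F-\tau$ are coprime to one another and to all of the $f_i$. By the claim, each has a prime factor whose multiplicity is prime to $\ell$. Comparing multiplicities gives $\ell\mid n_\tau$ for all $\tau$. Thus $UF^{-j}$ is an $\ell$th power in $\Qb(x,y)$, and therefore in $\cU$.
\end{proof}

Let $\cU_0\subset\cU$ be the subgroup of elements
\[
U=x^{-a}y^{-b}\prod_{i=0}^kf_i^{\lambda_i}\qquad\text{with}\qquad 2a=\lambda_0+\sum_{i=1}^k\lambda_ie_i,\quad 2b=\sum_{i=1}^k\lambda_i.
\]
The quotient $\cU/\cU_0$ is torsion-free. To $U\in\cU_0$ we attach the function
\[
u(s)=\frac12\Big(\lambda_0+\sum_{i=1}^k\lambda_i|s-e_i|\Big).
\]
This identifies $\cU_0$ with the group of continuous functions that are linear with integer coefficients on each $I_j$ and have opposite slopes on $I_0$ and $I_k$. The element $F$ corresponds to $H$. On the interior of $I_j$, the Wronskian $u'H-uH'$ is a constant $W_j\in\Z$. Since $u=a-bs$ on $I_0$ and $u=bs-a+\lambda_0$ on $I_k$, we have
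\begin{equation}\label{eq:wronskian}
W_0=a\beta-b\alpha,\qquad W_0-W_k=\lambda_0\beta-\gamma b,\qquad W_i-W_{i-1}=\lambda_iH(e_i)-c_iu(e_i)
\end{equation}
for $1\leq i\leq k$.

\begin{lemma}\label{lem:unit}
There are $U\in\cU_0$ and $W\in\Z$ such that $U\notin F^{\Z}\cdot\cU^\ell$ for every prime $\ell$, and
\[
W_0=\dots=W_{k-1}=W,\qquad W_k=W\big(1-\beta H(e_k)S\big).
\]
\end{lemma}

\begin{proof}
Let $\rho(s)=1$ for $s<e_k$ and $\rho(s)=1-\beta H(e_k)S$ for $s>e_k$. Define
\[
u_0(s)=H(s)\int_{-\infty}^s\frac{\rho(\sigma)}{H(\sigma)^2}\,d\sigma.
\]
Away from the $e_i$ we have $u_0'H-u_0H'=\rho$. Differentiating shows that $u_0$ is linear on each $I_j$. Its coefficients are rational, because its values at integers are. The integral of $H^{-2}$ over $I_k$ is $1/(\beta H(e_k))$, so the integral of $\rho H^{-2}$ over the real line vanishes. Thus $u_0/H$ tends to $0$ in both directions, and $u_0$ has slope $0$ on $I_0$ and on $I_k$.

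A positive integer multiple of $u_0$ therefore lies in $\cU_0$. It is not proportional to $H$, since its Wronskian is nonzero. The group $\cU_0/F^{\Z}$ is free abelian, so we may choose $U\in\cU_0$ whose class is indivisible and proportional to that of $u_0$. Then $u=Wu_0+W'H$ for some $W,W'\in\Q$. The Wronskian of $u$ is $W\rho$, and $W=W_0$ is an integer. Finally, the class of $U$ remains indivisible in $\cU/F^{\Z}$, because $\cU/\cU_0$ is torsion-free.
\end{proof}

We fix this $U$ from now on. The next lemma will be applied both to function fields and to local fields.

\begin{lemma}\label{lem:valuation}
Let $L$ be a field of characteristic $0$ with a valuation $w\colon L^*\to\Z$. Let $x,y\in L^*$ be such that $F(x,y)$ is nonzero and has valuation $0$. Then $w(U(x,y))$ is divisible by the numerator of $S$.
\end{lemma}

\begin{proof}
Put $m=w(x)$ and $n=w(y)$, and define integers $r_i\geq0$ by
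\[
w(f_0)=\min(m,0)+r_0,\qquad w(f_i)=\min(n,e_im)+r_i\quad(1\leq i\leq k).
\]
Then $r_0=0$ unless $m=0$, and for $i\geq1$ we have $r_i=0$ unless $n=e_im$. From the identity $2\min(p,q)=p+q-|p-q|$, we obtain
\[
w(U)=\sum_{i=0}^k\lambda_ir_i-\frac12\Big(\lambda_0|m|+\sum_{i=1}^k\lambda_i|n-e_im|\Big).
\]
The same formula holds for $w(F)$, with $(\gamma,c_1,\dots,c_k)$ in place of $(\lambda_0,\dots,\lambda_k)$.

If $m=n=0$, then $w(F)=0$ forces every $r_i$ to vanish, and $w(U)=0$. Otherwise at most one $r_i$ is nonzero, and $w(F)=0$ forces exactly one to be nonzero. If it is $r_0$, then $\gamma r_0=\beta|n|$, and \eqref{eq:wronskian} gives
\[
w(U)=\lambda_0r_0-b|n|=\frac{r_0(W_0-W_k)}{\beta}=r_0WH(e_k)\,S.
\]
If it is $r_i$ with $i\geq1$, then $c_ir_i=|m|H(e_i)$, and
\[
w(U)=\lambda_ir_i-|m|u(e_i)=\frac{r_i(W_i-W_{i-1})}{H(e_i)}.
\]
This is $0$ for $i<k$, and it is $-r_kW\beta S$ for $i=k$. In every case $w(U)$ lies in $\Z\cap S\Z$, which is generated by the numerator of $S$.
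\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curve}]
Embed $\Q(t)$ in $\Q(x,y)$ by $t\mapsto F$. By Lemma \ref{lem:saturated}(i), the generic fiber of $F\colon\mathbb{G}_m^2\to\mathbb{A}^1$ is geometrically irreducible. Let $\mathcal{C}/\Q(t)$ be its smooth projective model, whose function field is $\Q(x,y)$. Baker's inequality \cite{Baker,Beelen} says that the genus of $\mathcal{C}$ is at most the number of interior lattice points of $\Delta$. By Pick's formula, this is at most $V(H)$. The function $x$ has degree $2\beta$ on $\mathcal{C}$.

The valuation at any closed point of $\mathcal{C}$ vanishes on $F$. Lemma \ref{lem:valuation} therefore shows that $\dv(U)=ND$ for a divisor $D$ on $\mathcal{C}$. If $(N/\ell)D$ were principal for a prime $\ell\mid N$, then $U$ would lie in $\Q(F)^*\cdot\Q(x,y)^{*\ell}$. Lemmas \ref{lem:saturated}(ii) and \ref{lem:unit} rule this out. Hence $D$ defines a $\Q(t)$-point of exact order $N$ on the Jacobian of $\mathcal{C}$.

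Over a dense open subset of the $t$-line, $\mathcal{C}$ extends to a smooth proper family with geometrically irreducible fibers $C_t$, and the relation $\dv(U)=ND$ holds on each fiber. The class of $D$ is a section of the $N$-torsion of the relative Jacobian, which is finite \'etale. It therefore has order $N$ in every fiber.
\end{proof}

\begin{remark}\label{rem:limit}
Theorem \ref{thm:curve} cannot give an exponent below $3$ in Theorem \ref{thm:main}. Write $V=V(H)$. Then $V\geq\sum_{i<j}(j-i)=(k^3-k)/6$. By \eqref{eq:S} and \eqref{eq:V}, we have $S\leq 2V$, and the denominator of $S$ divides $\beta\prod_iH(e_i)\leq V^{k+1}$. Hence $\log N\ll V^{1/3}\log V$.
\end{remark}

\section{Progressions of sums of reciprocal cubes}\label{sec:cubes}

We will use the following elementary lemma twice.

\begin{lemma}\label{lem:greedy}
Let $B\geq1$ be an integer, and let $\omega_0,\dots,\omega_r$ be positive rational numbers with $\omega_i\leq\omega_0$ for all $i$. Put $\Gamma_i=\Z\omega_0+\dots+\Z\omega_i$, and let $\delta$ be the positive generator of $\Gamma_r$. Suppose that $[\Gamma_i:\Gamma_{i-1}]\leq B$ for $1\leq i\leq r$. Then there is an integer $m$ such that the sums $\sum_in_i\omega_i$, with integers $0\leq n_i\leq2B$, include $(m+n)\delta$ for all integers $0\leq n\leq\omega_0/\delta$.
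\end{lemma}

\begin{proof}
We show by induction on $i$ that every $z\in\Gamma_i$ with $|z|\leq B\omega_0$ has the form $\sum_{j\leq i}n_j\omega_j$ with integers $|n_j|\leq B$. This is clear for $i=0$. For $i\geq1$, the group $\Gamma_i/\Gamma_{i-1}$ has order at most $B$ and is generated by $\omega_i$. So there is an integer $n_i$ with $|n_i|\leq B$ and $n_iz\geq0$ such that $z-n_i\omega_i\in\Gamma_{i-1}$. The sign condition ensures that $|z-n_i\omega_i|\leq B\omega_0$, which completes the induction. Now apply this to $z=n\delta$ and add $B$ to every coefficient.
\end{proof}

It will matter that the integers in the next proposition are all of nearly the same size.

\begin{proposition}\label{prop:cubes}
Fix an integer $\nu\geq1$. For every integer $X\geq1$, there are positive integers $R\ll_\nu X^{1/\nu}$ and $P\ll_\nu X^2$, a set $\cD$ of integers in $[4R/5,R]$, and an integer $m$ with the following properties.
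\begin{enumerate}[$(i)$]
\item $P$ is divisible by $R$ and by every element of $\cD$.
\item For each integer $0\leq n\leq X$, some subset $\cD'\subseteq\cD$ satisfies
\[
\sum_{d\in\cD'}\frac1{d^3}=\frac{48(m+n)}{P^3}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Choose primes $11\leq\ell_1<\dots<\ell_\nu$, and define the constants
\[
L=48\ell_1\cdots\ell_\nu,\qquad B=\ell_\nu^3,\qquad Y=8L(B+1),\qquad\Lambda=(3Y)!.
\]
Let $a$ be the least integer with $2^{a\nu}\geq LX$. Let $\mathcal{Q}$ consist of $1$ and of all powers of the $\ell_i$ that are at most $2^a$, and let $M$ be the least common multiple of $\mathcal{Q}$. Then $X\leq M\leq2^{a\nu}\ll_\nu X$. We take
\[
R=2^a\Lambda/Y\qquad\text{and}\qquad P=2^a\Lambda M.
\]

For $q\in\mathcal{Q}$, let $\theta_q\in[1,2)$ be the quotient of $q$ by a power of $2$. List the numbers $\omega_q=\theta_q^{-3}$ in order of increasing $q$, starting from $\omega_1=1$. Each is a power of $2$ divided by $q^3$. So they satisfy the hypotheses of Lemma \ref{lem:greedy}, with successive indices of the form $\ell_i^3$ and with $\delta=M^{-3}$.

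A \emph{block} is a set $\{j+1,\dots,j+8\}$ with $L\mid j$. Its elements are prime to every $\ell_i$. We have
\begin{align*}
(j+1)^3+(j+4)^3+(j+6)^3+(j+7)^3&=4j^3+54j^2+306j+624,\\
(j+2)^3+(j+3)^3+(j+5)^3+(j+8)^3&=4j^3+54j^2+306j+672.
\end{align*}
This is Prouhet's splitting of the block into two halves. The two sums are consecutive multiples of $48$.

For each $q\in\mathcal{Q}$, choose $2B$ distinct blocks in the interval $[\theta_qY,5\theta_qY/4]$. This is possible because the interval has length at least $2L(B+1)$. To each element $i$ of these blocks, attach
\[
d(q,i)=\frac{2^a\theta_q\Lambda}{i}\in[4R/5,R].
\]
This is an integer dividing $P$. The $d(q,i)$ are distinct, since $q$ is the part of $d(q,i)/\Lambda$ supported on $\ell_1,\dots,\ell_\nu$. Let $\cD$ be the set of all of them.

We have $d(q,i)^{-3}=(2^a\Lambda)^{-3}\,i^3\omega_q$. By selecting one half of each block, we therefore obtain subsets of $\cD$ whose reciprocal cubes sum to
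\[
\frac{48}{(2^a\Lambda)^3}\sum_{q\in\mathcal{Q}}(m_q+n_q)\omega_q.
\]
Here the $m_q$ are fixed integers, and the integers $0\leq n_q\leq2B$ are arbitrary. By Lemma \ref{lem:greedy}, these sums include $M^3+1$ consecutive multiples of $48/P^3$.
\end{proof}

\section{Polygons inscribed in a parabola}\label{sec:parabola}

In this section we construct the function $H$ needed for Theorem \ref{thm:main}.

\begin{proposition}\label{prop:H}
Let $\epsilon>0$. For all sufficiently large $N$, there is a primitive admissible function $H$ such that $N$ divides the numerator of $S(H)$, and
\[
V(H)\ll_\epsilon(\log N)^{3+\epsilon},\qquad\beta\ll_\epsilon(\log N)^{1+\epsilon}.
\]
\end{proposition}

We may ignore primitivity. Indeed, dividing $H$ by $\gcd(\alpha,\beta,\gamma,c_1,\dots,c_k)$ multiplies $S(H)$ by an integer and does not increase $V(H)$ or $\beta$.

\subsection{The parameters}
Fix an integer $\nu>\max(13,78/\epsilon)$. Implied constants may depend on $\nu$. Let $T$ be the power of $4$ with $3\log_2N\leq T<12\log_2N$. Apply Proposition \ref{prop:cubes} with $X=T^{13}$ to obtain $R\ll T^{13/\nu}$, $P\ll T^{26}$ and $\cD$. Let
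\[
Z=2^7\cdot3^c,\qquad\text{where}\qquad 2TR<3^c\leq6TR.
\]
For large $N$ we have $2Z\leq T^2$. Define
\[
\cM=\{Z,Z+2,\dots,Z+2T-2\},\qquad q_e=\frac{(e-1)^2e^2(e+1)^2}{2}\quad(e\in\cM),
\]
and let $Q$ be the least common multiple of the $q_e$. Write $Z_-=Z-1$ and $Z_+=Z+2T-1$. These two integers are prime to $6$, as $T\equiv1\pmod 3$. They are also prime to each other, as their difference is a power of $2$.

\subsection{The functions}
Let
\[
\cE_0=\{df:\ d\in\cD,\ f\text{ odd},\ Z_-\leq f\leq Z_+\}.
\]
The intervals $[dZ_-,dZ_+]$ for $d\in\cD$ are disjoint, because $2Td<Z_-$. Let $s_0$ and $s_1$ be the least and greatest elements of $\cE_0$. Then
\[
0.79\,RZ\leq s_0<s_1\leq1.01\,RZ.
\]

For a subset $\Omega\subseteq\cD\times\cM$, put $\cE_\Omega=\cE_0\cup\{de:(d,e)\in\Omega\}$. Let $H_\Omega$ be the continuous function that equals $s^2$ on $\cE_\Omega$, is linear between consecutive points of $\cE_\Omega$, and has slope $-\beta$ to the left of $s_0$ and slope $\beta$ to the right of $s_1$, where
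\[
\beta=4RZ.
\]
Between consecutive points $\sigma<\sigma'$ of $\cE_\Omega$, we have $H_\Omega(s)=(\sigma+\sigma')s-\sigma\sigma'$, with $0<\sigma+\sigma'<\beta$. So $H_\Omega$ is convex, and its pieces have integer coefficients. The sum of its two extreme pieces is
\[
\gamma=s_0^2+s_1^2-\beta(s_1-s_0)\geq(2\cdot0.79^2-4\cdot0.22)(RZ)^2>0.
\]
Hence $H_\Omega$ is admissible. Since $RZ\ll TR^2$, formula \eqref{eq:V} yields
\begin{equation}\label{eq:size}
\beta\ll T^{1+26/\nu}\qquad\text{and}\qquad V(H_\Omega)\leq4\beta s_1^2\ll T^{3+78/\nu}.
\end{equation}

Inserting the point $de$ between $d(e-1)$ and $d(e+1)$ changes \eqref{eq:S} by
\[
\frac1{d^3}\left(\frac1{(e-1)^2e^2}+\frac1{e^2(e+1)^2}-\frac2{(e-1)^2(e+1)^2}\right)=\frac1{d^3q_e}.
\]
Different insertions affect different terms of \eqref{eq:S}, so
\begin{equation}\label{eq:increments}
S(H_\Omega)=S(H_\emptyset)+\sum_{(d,e)\in\Omega}\frac1{d^3q_e}.
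\end{equation}

The next lemma is what allows $N$ to have small prime factors.

\begin{lemma}\label{lem:denominator}
The number $S(H_\emptyset)$ is an integer multiple of $48/(P^3Q)$.
\end{lemma}

\begin{proof}
Let $f$ and $f'$ be coprime odd integers in $[Z_-,Z_+]$. Then $f^2f'^2\mid Q$. Also $Z^2/2=2^{13}3^{2c}$ divides $Q$. Neither $f$ nor $f'$ is divisible by $3^c$, because each differs from $Z$ by a nonzero integer smaller than $3^c$ in absolute value. It follows that
\begin{equation}\label{eq:48}
48f^2f'^2\mid Q.
\end{equation}

We now examine the terms of \eqref{eq:S}. Two consecutive points $df$ and $d(f+2)$ of $\cE_0$ contribute $2/(d^3f^2(f+2)^2)$. Two consecutive points $dZ_+$ and $d'Z_-$ contribute
\[
\left(\frac{Z_-}{d^2d'}-\frac{Z_+}{dd'^2}\right)\frac1{Z_-^2Z_+^2}.
\]
Both are multiples of $48/(P^3Q)$, by \eqref{eq:48} and Proposition \ref{prop:cubes}(i). Each of the two remaining terms has the form $1/(4RZd^2Z_\pm^2)$. Here $Rd^2\mid P^3$. Moreover $192Z$ divides $Z^2/2$ and is prime to $Z_\pm$, so that $192ZZ_\pm^2\mid Q$.
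\end{proof}

\subsection{Proof of Proposition \ref{prop:H} and Theorem \ref{thm:main}}
Apply Lemma \ref{lem:greedy} to the numbers $1/q_e$ for $e\in\cM$, in order of increasing $e$. Here $\omega_0=1/q_Z$ and $\delta=1/Q$. Since $1\in\Gamma_0$, each index is at most the corresponding $q_e$, so we may take $B=T^{12}\geq(2Z)^6$. Note that $2B\leq X$.

For each $e\in\cM$ separately, Proposition \ref{prop:cubes} lets us choose the set $\{d:(d,e)\in\Omega\}$ so that its reciprocal cubes sum to $48(m+n_e)/P^3$, where $0\leq n_e\leq2B$ is arbitrary. Combining \eqref{eq:increments} with Lemmas \ref{lem:greedy} and \ref{lem:denominator}, we find an integer $m'$ such that $S(H_\Omega)$ takes each of the values
\begin{equation}\label{eq:progression}
\frac{48(m'+n)}{P^3Q},\qquad n=0,1,\dots,Q/q_Z.
\end{equation}

Write $Q=Q_1Q_2$, where $Q_2$ is the largest divisor of $Q$ prime to $N$. Every prime up to $2T$ divides an integer in $[Z_-,Z_+]$, and hence divides $Q$. By Chebyshev's estimate, the product of these primes is at least $2^T$ for large $T$. Therefore $Q_2\geq2^T/N$. We also have $N^2\leq2^{2T/3}$ and $P^3q_Z\ll T^{90}$. So $Q_2\geq NP^3q_Z$ for large $N$, which is to say that
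\[
Q/q_Z\geq NP^3Q_1.
\]
We can thus choose $n$ in \eqref{eq:progression} with $NP^3Q_1\mid m'+n$. For the corresponding $\Omega$, the positive number $S(H_\Omega)$ is an integer multiple of $N/Q_2$. Its numerator is therefore divisible by $N$. Together with \eqref{eq:size}, this proves Proposition \ref{prop:H}.

For large $N$, apply Theorem \ref{thm:curve} to the function given by Proposition \ref{prop:H}. A multiple of the resulting torsion point has order $N$. Each of the finitely many remaining values of $N$ is handled by passing to a large multiple of it. This proves Theorem \ref{thm:main}. \qed

\section{Tate--Shafarevich groups}\label{sec:sha}

We now prove Theorem \ref{thm:sha}. By \cite{SW}, every prime is the order of an element of some Tate--Shafarevich group over $\Q$, so we may assume that $p$ is large. Let $H$ be given by Proposition \ref{prop:H} with $N=p$, and let $U$ and $W$ be as in Lemma \ref{lem:unit}. We may assume that $V(H)<p$. Then no $H(e_i)$ is divisible by $p$, by \eqref{eq:V}.

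\begin{lemma}\label{lem:W}
The integer $W$ is prime to $p$.
\end{lemma}

\begin{proof}
Suppose that $p\mid W$. Since $S(H)$ is $p$-integral, every $W_j$ is then divisible by $p$. So on each $I_j$, the linear polynomial $u$ is congruent modulo $p$ to a scalar multiple of $H$. The scalars on adjacent intervals agree, since $p\nmid H(e_i)$. Hence $U\in F^{\Z}\cdot\cU_0^p$, contrary to Lemma \ref{lem:unit}.
\end{proof}

By a theorem of Nagell \cite{Nagell}, there is an imaginary quadratic field $K$ whose class number is divisible by $p$. Call $t\in K^*$ \emph{good} if it lies in the open subset of the $t$-line found in the proof of Theorem \ref{thm:curve}. All but finitely many $t$ are good. For good $t$, the divisor $\dv(U)/p$ defines a point of order $p$ on the Jacobian $J_t$ of $C_t$. Dualizing the quotient by this point gives an isogeny $B_t\to J_t$ with kernel $\mu_p$. For each field $L\supseteq K$, we write
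\[
\delta_t\colon J_t(L)\longrightarrow H^1(L,\mu_p)=L^*/L^{*p}
\]
for the connecting homomorphism. On the class of an $L$-rational divisor of degree $0$ whose support avoids $\dv(U)$, it is given by evaluating $U$; see \cite[\S2]{Schaefer}.

\begin{lemma}\label{lem:local}
\begin{enumerate}[$(i)$]
\item If $t$ is good and $v$ is a finite place with $v(t)=0$, then every element of $\delta_t(J_t(K_v))$ has valuation $0$ modulo $p$.
\item Let $\mathfrak{q}\nmid\beta$ be a prime of $K$. There is a good $t$, which is a unit away from $\mathfrak{q}$, such that $\delta_t(J_t(K_{\mathfrak{q}}))$ contains an element of valuation $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The maximal unramified extension of $K_v$ has trivial Brauer group. Over that extension, each point of $J_t(K_v)$ is thus represented by a rational divisor, which we may move into the smooth locus of the affine curve $F=t$ in $\mathbb{G}_m^2$. Now apply Lemma \ref{lem:valuation} to the residue field of each point in its support. These fields are totally ramified over the maximal unramified extension, so taking norms preserves normalized valuations.

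(ii) Let $v$ be the valuation at $\mathfrak{q}$. Let $\pi$ generate a principal power of $\mathfrak{q}$, with $v(\pi)>\alpha$ so large that $t=(-1)^\gamma\pi^{-\alpha\beta}$ is good. Let $z\in K_{\mathfrak{q}}$ have valuation $0$ or $1$, and substitute $x=(\pi z)^\beta$ and $y=z^\alpha y_1$. The equation $F=t$ becomes
\[
y_1^\beta(1-x)^\gamma\prod_{i=1}^k\Big(1-\frac{x^{e_i}}{z^\alpha y_1}\Big)^{c_i}=1.
\]
Modulo $\mathfrak{q}$ this reads $y_1^\beta=1$. By Hensel's lemma it has a simple root $y_1\equiv1$, which gives a point of $C_t(K_{\mathfrak{q}})$. At this point,
\[
v(U)=b\,v(y)-a\,v(x)=-a\beta\,v(\pi)-W\,v(z),
\]
by \eqref{eq:wronskian}. The difference of the points obtained from $v(z)=0$ and $v(z)=1$ therefore maps to an element of valuation $W$. By Lemma \ref{lem:W}, some multiple of this difference has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sha}]
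Choose a prime $\mathfrak{q}_1\nmid p\beta$ of $K$ whose ideal class is not a $p$th power. Let $t_1$ be given by Lemma \ref{lem:local}(ii). Let $\Sigma$ consist of $\mathfrak{q}_1$, the primes above $p$, and the primes of bad reduction of $J_{t_1}$. By weak approximation, there is an element $\xi\in K^*$ such that:
\begin{enumerate}[(a)]
\item at $\mathfrak{q}_1$, it has valuation $1$ and lies in $\delta_{t_1}(J_{t_1}(K_{\mathfrak{q}_1}))$;
\item at every other prime of $\Sigma$, it is the $p$th power of a local unit.
\end{enumerate}
These conditions are unchanged when $\xi$ is multiplied by an element close to $1$ at the primes of $\Sigma$. Every ray class contains infinitely many primes, so we may also arrange that $(\xi)=\mathfrak{q}_1\mathfrak{q}_2$ for a prime $\mathfrak{q}_2\notin\Sigma$ not dividing $\beta$. Let $t_2$ be given by Lemma \ref{lem:local}(ii) for $\mathfrak{q}_2$, and set
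\[
A_0=(B_{t_1}\times B_{t_2})\big/\{(\zeta,\zeta^{-1}):\zeta\in\mu_p\}.
\]
The natural isogeny $\phi\colon A_0\to J_{t_1}\times J_{t_2}$ has kernel $\mu_p$. By functoriality, its connecting homomorphism is $(P_1,P_2)\mapsto\delta_{t_1}(P_1)\delta_{t_2}(P_2)$.

We claim that $\xi$ belongs to the $\phi$-Selmer group. There is no condition at the complex place, and the conditions at $\Sigma$ hold by (a) and (b). At a prime $v\notin\Sigma$, the group $\delta_{t_1}(J_{t_1}(K_v))$ is the unramified subgroup, which consists of the classes of units. This deals with every $v\neq\mathfrak{q}_2$. At $\mathfrak{q}_2$, the image of $\delta_{t_2}$ supplies a uniformizer as well. The claim follows.

Suppose now that $\xi=\delta_{t_1}(P_1)\delta_{t_2}(P_2)$ in $K^*/K^{*p}$, with $P_i\in J_{t_i}(K)$. By Lemma \ref{lem:local}(i), the element $\delta_{t_i}(P_i)$ has valuation $0$ modulo $p$ away from $\mathfrak{q}_i$. In particular, $\delta_{t_1}(P_1)$ has the same valuation as $\xi$ at $\mathfrak{q}_1$, modulo $p$. So a representative of $\delta_{t_1}(P_1)$ generates $\mathfrak{q}_1$ times the $p$th power of an ideal. This contradicts the choice of $\mathfrak{q}_1$.

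Thus $\xi$ has nonzero image in $\Sha(A_0/K)[p]$. Let $A$ be the Weil restriction of $A_0$ from $K$ to $\Q$. Then $\Sha(A)\simeq\Sha(A_0/K)$ by Shapiro's lemma, and $\dim A\leq4V(H)\ll_\epsilon(\log p)^{3+\epsilon}$.
\end{proof}

\section{Examples}\label{sec:example}

Take $\gamma=c_1=c_2=1$ and $(e_1,e_2)=(1,2)$. Then $\beta=H(1)=H(2)=1$, so $S(H)=3$. The curves
\[
(x-1)(y-x)(y-x^2)=t\,x^2y
\]
form a classical pencil of elliptic curves with a rational point of order $6$. Theorem \ref{thm:curve} recovers the point of order $3$.

For a larger example, take $\gamma=1$, all $c_i=1$, and $(e_1,\dots,e_6)=(1,2,3,5,8,12)$. Then $\alpha=16$ and $\beta=3$, and the values of $H$ at the $e_i$ are $13,11,10,10,13,21$. By \eqref{eq:S},
\[
S(H)=\frac1{39}+\frac1{143}+\frac1{110}+\frac2{100}+\frac3{130}+\frac4{273}+\frac1{63}=\frac{51949}{450450}.
\]
The Newton polygon has area $81$ and $14$ lattice points on its boundary, so it has $75$ interior lattice points. Hence, for all but finitely many $t\in\Q$, the curve
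\[
(x-1)(y-x)(y-x^2)(y-x^3)(y-x^5)(y-x^8)(y-x^{12})=t\,x^{16}y^3
\]
has genus at most $75$ and gonality at most $6$, and its Jacobian has a rational point of prime order $51949$.

\end{document}
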